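# Prescribing digit frequencies in all bases at once

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the digit statistics of a real number can be prescribed in all integer bases simultaneously, provided that the total entropy deficiency is at most 1. For ergodic statistics, the resulting set has exactly the Hausdorff dimension predicted by independence of the bases. This gives a lower bound matching the upper bounds of Shmerkin, Wu and Corso–Shmerkin, and a Besicovitch–Eggleston formula in several bases. For integers, we prove the Bloom–Croot conjecture on small digits in its full range, up to $o(\log n)$ exceptional digits. In particular, there are $N^{0.02595\ldots+o(1)}$ integers $n<N$ for which $\binom{2n}{n}$ is prime to 3 and is divisible by 5 and 7 only to powers $o(\log N)$.

## 1. Introduction

A *base* is an integer $b\ge2$. Two bases are *independent* if the ratio of their logarithms is irrational. Identify $\mathbb T=\mathbb R/\mathbb Z$ with $[0,1)$ and put $T_bx=bx\bmod 1$. A real number is *generic* for a $T_b$-invariant probability measure $\mu$ if its $T_b$-orbit equidistributes for $\mu$. The *deficiency* of a probability vector $p$ on $\{0,\dots,b-1\}$, and that of $\mu$, are
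$$\delta(p)=1-\frac{H(p)}{\log b},\qquad \delta(\mu)=1-\frac{h_{KS}(\mu)}{\log b},$$
where $H$ is Shannon entropy and $h_{KS}$ is Kolmogorov–Sinai entropy. We write $\dim$ for Hausdorff dimension and $a_+=\max(a,0)$.

By the Besicovitch–Eggleston theorem [9], the numbers with digit frequencies $p$ in base $b$ form a set of dimension $1-\delta(p)$. If expansions in independent bases are unrelated, then deficiencies should add, and any requirements of total deficiency at most 1 should be compatible.

### Previous results

Cassels [6] and Schmidt [22] showed that normality in one base does not imply normality in an independent base. Pollington [20] obtained full dimension in Schmidt's theorem. Becher, Bugeaud and Slaman [3] determined all possible sets of bases to which a number can be simply normal. Nandakumar and Pulari [19] prescribed lower limits of block entropies in all bases. These constructions bias one base at a time while the other bases look normal. Similarly, a typical point of an ergodic $T_b$-invariant measure of positive entropy is normal in every independent base [15, 14].

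The expected *upper* bound for intersections of closed invariant sets was conjectured by Furstenberg [11]. It was proved for two bases by Shmerkin [23] and Wu [24], with a further proof by Austin [2], and for any number of bases by Corso and Shmerkin [7]. I know of no earlier general lower bound reaching the predicted value when two bases are biased. The problem of quantifying simultaneous non-normality is raised in [1, §2.4.2].

For integers, Graham asked whether $\binom{2n}{n}$ is prime to 105 infinitely often, that is, whether infinitely many $n$ have only small digits in bases 3, 5 and 7. The analogue for two primes was proved in [10]. Pomerance's heuristic [21] predicts $N^{0.02595\ldots}$ solutions up to $N$. Bloom and Croot [4, Conjecture 1] conjectured that there are infinitely many integers with small digits in several independent bases whenever the total deficiency is less than 1. Improving on [8], they proved this up to $\varepsilon\log n$ exceptional digits for very large bases. For three primes their stated threshold is $10^{94}$, and they obtain $\gg\log N$ integers up to $N$.

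### New results

Let $\mathcal B$ be a finite or infinite set of pairwise independent bases. For $b\in\mathcal B$ and $m\geq1$, let $p_{b^m}$ be a probability vector on the digits in base $b^m$. A digit in base $b^{mr}$ is a word of $r$ digits in base $b^m$. Call the family *consistent* if $p_{b^m}$ is always the average of the $r$ marginals of $p_{b^{mr}}$. The digit frequencies of a real number, when they exist, are necessarily consistent.

**Theorem A.** *Let $(p_{b^m})$ be consistent, and suppose that*
$$\Delta=\sum_{b\in\mathcal B}\ \sup_m\delta(p_{b^m})\le1 .$$
*Then uncountably many $x\in[0,1]$ have digit frequencies $p_{b^m}$ in base $b^m$ for all $b\in\mathcal B$ and $m\ge1$. They form a set of dimension at least $1-\Delta$.*

If $\mathcal B$ is the set of bases that are not perfect powers, this prescribes the frequencies in every base. The theorem of [3] follows from the case of arbitrarily small $\Delta$ (Remark 6.1).

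A *digit set* in base $g$ is a set $K=\{\sum_{j\ge1}a_jg^{-j}:a_j\in A\}$, where $A\subset\{0,\dots,g-1\}$ and $|A|\ge2$. It has dimension $\log|A|/\log g$. Call $K$ *admissible* if $K=[0,1]$, or if $g$ is independent of every $b\in\mathcal B$.

**Theorem B.** *Let $K$ be admissible. For each $b\in\mathcal B$, let $\mu_b$ be $T_b$-invariant and let $f_b$ be an increasing affine map. Put $\Delta=\sum_b\delta(\mu_b)$ and*
$$E=\{x\in K: f_b(x)\text{ is generic for }\mu_b\text{ for all }b\in\mathcal B\}.$$
*If $\Delta\le\dim K$, then $E$ is uncountable and $\dim E\ge\dim K-\Delta$. If all the $\mu_b$ are ergodic, then for every value of $\Delta$,*
$$\dim E=(\dim K-\Delta)_+ .$$

**Theorem C.** *For $b\in\mathcal B$, let $p_b$ be a probability vector with positive entries, and suppose that*
$$\sum_b\log_b\big(b\max_a p_b(a)\big)\le1. \tag{1.1}$$
*Then the numbers with digit frequencies $p_b$ in base $b$ for all $b\in\mathcal B$ form a set of dimension exactly $1-\sum_b\delta(p_b)$.*

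For example, the numbers with binary frequencies $(\frac23,\frac13)$ and ternary frequencies $(\frac12,\frac14,\frac14)$ form a set of dimension $0.8646\ldots$.

In the next two statements, each integer $0\le n<N$ is written with $\lceil\log_bN\rceil$ digits in base $b$, and $\varepsilon_N$ is any sequence tending to 0 sufficiently slowly.

**Theorem D.** *Let $b_1,\dots,b_d$ be pairwise independent.*

1. *If $\Delta=\sum_i\delta(p_i)<1$, then at least $N^{1-\Delta-o(1)}$ integers $n<N$ have digit frequencies within $\varepsilon_N$ of $p_i$ in base $b_i$ for every $i$.*
2. *Let $A_i\subset\{0,\dots,b_i-1\}$ satisfy $\Delta=\sum_i(1-\log_{b_i}|A_i|)<1$. Then $N^{1-\Delta+o(1)}$ integers $n<N$ have, for every $i$, at most $\varepsilon_N\log N$ base-$b_i$ digits outside $A_i$.*

**Corollary E.**

1. *The number of $n<N$ with $3\nmid\binom{2n}{n}$ and $v_5\binom{2n}{n}+v_7\binom{2n}{n}\le\varepsilon_N\log N$ is $N^{\gamma+o(1)}$, where*
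$$\gamma=\log_32+\log_53+\log_74-2=0.02595\ldots$$
2. *The number of $n<N$ whose binary and ternary digit sums differ by at most $\varepsilon_N\log N$ is $N^{0.98151\ldots+o(1)}$.*

The second exponent is the one obtained heuristically by de la Bretèche, Stoll and Tenenbaum [5].

The existence statements and lower bounds are the main contribution. The upper bounds are close to [23, 24, 7], and we include a short proof of them. We do not remove the $o(\log N)$ exceptional digits, so Graham's question itself remains open. We also do not prove equality in Theorem A in general, or decide whether irrational solutions exist when $\Delta>1$.

### Method

Inside a short interval, the next digits in several bases are governed by a line segment in a torus. Most segments contain the expected number of points with the desired digits (§3). The difficulty is that the segment is dictated by earlier choices, so it might always be exceptional.

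We choose each new block of digits at random, by a rule that sees the segment only at the resolution of one block. An entropy theorem (§2) shows that every such rule with a fixed number $R\geq2$ of options spreads the segments almost uniformly. Exceptional segments are therefore rarely met (§4).

The entropy theorem builds on Austin's use of pairs of points on a line [2] and on the local entropy averages of Hochman and Shmerkin [13]. To treat three or more bases without transcendence hypotheses, we induct along the osculating flag of a curve of directions. Such flags also appear in restricted projection theory [12].

## 2. An entropy theorem

Fix pairwise independent bases $b_1,\dots,b_d$, and a base $M$ independent of each of them. Operations on vectors are coordinatewise, and $b=(b_i)$. The numbers $\alpha_i=\log M/\log b_i$ are irrational. For $\theta\in[0,1)^d$ put
$$\lambda(\theta)=b^{-\theta},\qquad \kappa(\theta)=\lfloor\theta+\alpha\rfloor,\qquad \theta^+=\theta+\alpha-\kappa(\theta).$$
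Then $b^{\kappa(\theta)}\lambda(\theta)=M\lambda(\theta^+)$.

A *state* $(\theta,y)\in\mathbb T^d\times\mathbb T^d$ represents the segment $x\mapsto y+x\lambda(\theta)$, $0\le x\le1$. On the compact space $\Omega=\mathbb T^d\times\mathbb T^d\times\{0,\dots,M-1\}^{\mathbb N}$ define
$$F(\theta,y,u_1u_2\dots)=\big(\theta^+,\ b^{\kappa(\theta)}y+u_1\lambda(\theta^+),\ u_2u_3\dots\big).$$
Define also the functions
$$x=\sum_{j\geq1} u_jM^{-j},\qquad z=y+x\lambda(\theta)\bmod1\in[0,1)^d,\qquad w=\big(x,\ z/\lambda(\theta)\big)\in\mathbb R^{d+1}.$$
A subscript $n$ on $\theta,y,x,z,w$ denotes composition with $F^n$; a subscript $i$ denotes a coordinate. With $\kappa_n=\kappa(\theta_{n-1})$ and $a_n=\lfloor b^{\kappa_n}z_{n-1}\rfloor$, we have
$$z_n=b^{\kappa_n}z_{n-1}-a_n,\qquad w_n=Mw_{n-1}-\big(u_n,\ a_n/\lambda(\theta_n)\big).$$
The symbol $\sigma_n=(\kappa_n,a_n,u_n)$ takes finitely many values. Write $\sigma_1^L=(\sigma_1,\dots,\sigma_L)$, and similarly $u_1^L$. Then
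$$w=\xi_L+M^{-L}w_L,\quad\text{where $\xi_L$ is a function of }(\theta,\sigma_1^L). \tag{2.1}$$

For a vector $Y$ put $[Y]_L=\lfloor M^LY\rfloor$. The word $\sigma_1^L$ records $L$ digits of $x$ and $\lfloor\theta_i+L\alpha_i\rfloor$ digits of $z_i$. This gives two facts.

* **(F1)** The word $\sigma_1^L$ alone determines $(x,z)$ up to $O(M^{-L})$.
* **(F2)** Given $\theta$, each of $\sigma_1^L$ and $([y]_L,u_1^L)$ determines the other up to $C_0$ possibilities. The constant $C_0$ depends only on $b_1,\dots,b_d$, and not on $M$.

In this section entropies are in base $M$. We repeatedly use the fact that a bounded ambiguity costs $O(1)$ entropy. In particular, $H([Y]_L\mid\cdot\,)$ changes by $O(1)$ if $Y$ is perturbed by $O(M^{-L})$, or is moved by a uniformly bi-Lipschitz affine map known from the conditioning.

Let $P$ be an $F$-invariant probability measure. Passing to the natural extension, we index all variables by $n\in\mathbb Z$. Let $\mathcal P_n$ be the $\sigma$-algebra generated by $(\sigma_j)_{j\le n}$, and let $h=h(P)=H(\sigma_1\mid\mathcal P_0)$ be the entropy rate. Since $\alpha_i$ is irrational,
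$$\theta_{0,i}=\sup_{m\geq1}(\theta_{0,i}-\theta_{-m,i})=\sup_{m\geq1}\sum_{-m<j\le0}(\alpha_i-\kappa_{j,i}).$$
So $\theta$ is $\mathcal P_0$-measurable, and therefore
$$Lh=H(\sigma_1^L\mid\mathcal P_0)\le H(\sigma_1^L\mid\theta)\le H(\sigma_1^L)=Lh+o(L). \tag{2.2}$$

**Theorem 2.1.** *The limit $\chi(P)=\lim_L\frac1LH([y]_L\mid\theta)$ exists, and the following hold.*

* **(a)** $h(P)\ge\chi(P)+\limsup_L\frac1LH(u_1^L\mid\theta,y)$.
* **(b)** *If the conditional law of $x$ given $(\theta,y)$ is almost surely non-atomic, then $\chi(P)=d$.*
* **(c)** *If $P$ is ergodic, then $\chi(P)=\min(h(P),d)$.*

*Proof.* **Step 1: a flag.** Let $G$ be the closure of $\mathbb Z\alpha$ in $\mathbb T^d$. The law of $\theta$ is $G$-invariant. The identity component of $G$ is a subtorus which projects onto every coordinate circle. Hence there is $v\in\mathbb Z^d$, with no zero coordinate, such that $\tau v\in G$ for all real $\tau$. By pairwise independence, the vector
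$$c=(0,\ v_1\log b_1,\ \dots,\ v_d\log b_d)$$
has distinct coordinates. Its powers $c^0=(1,\dots,1),c^1,\dots,c^d$ therefore form a basis of $\mathbb R^{d+1}$. Write
$$w=\sum_{j=0}^dw^{(j)}c^j,\qquad \pi_kw=(w^{(k)},\dots,w^{(d)}),\qquad\pi_{d+1}w=0 .$$
Then $w^{(0)}=x$. Also $\pi_1w$ is a fixed invertible linear image of $(z-x\lambda(\theta))/\lambda(\theta)$, and $z-x\lambda(\theta)\in y+\{0,-1\}^d$. Thus
$$H([y]_L\mid\theta)=H([\pi_1w]_L\mid\theta)+O(1).$$
Moreover, conditioning on $(\theta,\pi_1w)$ means conditioning on $(\theta,y)$ and on a finite partition.

**Step 2: entropy rates.** Put $\chi_k(L)=H([\pi_kw]_L\mid\mathcal P_0)$. For a constant $0\le\tau\le M^{-\max(L,L')}$, let $\hat w=e^{-\tau c}w$. We claim that
$$H\big([\pi_k\hat w]_L,\,[\pi_l\hat w]_{L+L'}\mid\mathcal P_0\big)\ge\chi_k(L)+\chi_l(L')-O(1). \tag{2.3}$$
Since $\hat w=w+O(M^{-L})$, the first variable has conditional entropy $\chi_k(L)+O(1)$. It takes $O(1)$ values given $\mathcal P_L$. By (2.1),
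$$\hat w=e^{-\tau c}\xi_L+M^{-L}w_L+O(M^{-L-L'}).$$
By stationarity, the second variable therefore has entropy $\chi_l(L')+O(1)$ given $\mathcal P_L$. The chain rule gives (2.3).

Taking $\tau=0$ and $l=k$ shows that $\chi_k(L)$ is superadditive up to a constant. So $\chi_k=\lim\chi_k(L)/L$ exists. Given $(\theta,\sigma_1^L)$, the variable $[\pi_kw]_L$ takes $O(1)$ values. By (2.2), writing $I$ for mutual information,
$$0\le H([\pi_kw]_L\mid\theta)-\chi_k(L)\le I(\sigma_1^L;\mathcal P_0\mid\theta)+O(1)=o(L).$$
Hence
$$H([\pi_kw]_L\mid\theta)=\chi_kL+o(L). \tag{2.4}$$
In particular $\chi(P)=\chi_1$ exists, and it is at most $d$. By (F2) and (2.2),
$$Lh+o(L)=H([y]_L\mid\theta)+H(u_1^L\mid[y]_L,\theta),$$
which gives (a).

**Step 3: proof of (b).** We prove by induction on $k=1,\dots,d$ that
$$\chi_k\ge\chi_{k+1}+1. \tag{2.5}$$
Since $\chi_{d+1}=0$, this gives $\chi_1\ge d$.

Let $L$ be large and put $Y=[\pi_kw]_{2L}$. Take two copies of the process which share the value of $(\theta,Y)$ and are conditionally independent given it. Mark the second copy by a prime. Put $r=w-w'$, and write $\sigma,\sigma'$ for the two words $\sigma_1^{2L}$.

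*The two points are separated.* For each $\varepsilon\in(0,1)$ we claim that
$$q_L:=\Pr\big(|r^{(k-1)}|<M^{-\varepsilon L}\big)\longrightarrow0. \tag{2.6}$$
Suppose first that $k=1$, so that $r^{(0)}=x-x'$. For fixed $n$ and large $L$, conditional independence and Jensen's inequality give
$$q_L\le3\,\mathbb E\max_j\Pr([x]_n=j\mid\theta,Y)\le3\,\mathbb E\max_j\Pr([x]_n=j\mid\theta,\pi_1w).$$
The last expression tends to 0 as $n\to\infty$, by non-atomicity.

Now suppose that $k\ge2$. By (2.4) and the induction hypothesis,
$$H([w'^{(k-1)}]_{2L}\mid\theta,Y)=2L(\chi_{k-1}-\chi_k)+o(L)\ge2L-o(L).$$
Conditioning further on $w$ does not change this entropy. Splitting according to the event in (2.6) then bounds it by $2L-\varepsilon Lq_L+O(1)$. So $q_L\to0$ in this case too.

*Blurring the direction.* Let $\tau$ be uniform on $[0,M^{-L})$ and independent of everything else. Put $\eta=\theta-\tau v\in\mathbb R^d$. By $G$-invariance, $\eta\bmod1$ is independent of $\tau$. It determines $\eta$ up to $O(1)$ possibilities, so
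$$H([\tau]_{2L}\mid\eta)\ge L-O(1). \tag{2.7}$$
Put $\hat w=e^{-\tau c}w=(x,b^\eta z)$, and define $\hat w'$ in the same way. By (F1), the pair $(\sigma,\eta)$ determines $\hat w$ up to $O(M^{-2L})$, and likewise for $(\sigma',\eta)$ and $\hat w'$.

Since the copies share $Y$, we have $r=\sum_{j<k}r^{(j)}c^j+O(M^{-2L})$. Also $\hat r:=\hat w-\hat w'=r-\tau cr+O(M^{-2L})$. Therefore
$$\hat r^{(k-1)}=r^{(k-1)}+O(M^{-L}),\qquad \hat r^{(k)}=-\tau\hat r^{(k-1)}+O(M^{-2L}),\qquad \pi_{k+1}\hat r=O(M^{-2L}). \tag{2.8}$$
We now estimate $H(\sigma,\sigma'\mid\eta)$ in two ways.

*Lower bound.* Outside the event in (2.6), the first two relations in (2.8) allow us to compute $\tau$ from $(\sigma,\sigma',\eta)$ with error $O(M^{-(2-\varepsilon)L})$. Thus
$$H([\tau]_{2L}\mid\sigma,\sigma',\eta)\le(\varepsilon+q_L)L+O(1).$$
As $\varepsilon$ is arbitrary, this entropy is $o(L)$. By the chain rule and (2.7),
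$$H(\sigma,\sigma'\mid\eta)\ge L+H(\sigma,\sigma'\mid\eta,\tau)-o(L)=L+H(\sigma,\sigma'\mid\theta)-o(L).$$
Conditional independence gives
$$H(\sigma,\sigma'\mid\theta)\ge H(\sigma\mid\theta)+H(\sigma'\mid\theta,Y)\ge2H(\sigma\mid\theta)-H(Y\mid\theta).$$
Using (2.2) and (2.4), we obtain
$$H(\sigma,\sigma'\mid\eta)\ge(1+4h-2\chi_k)L-o(L). \tag{2.9}$$

*Upper bound.* Let $Q=([\pi_k\hat w]_L,[\pi_{k+1}\hat w]_{2L})$, and define $Q'$ from $\hat w'$. By (2.8), $Q-Q'=O(1)$. So each of $(\sigma,\eta)$ and $(\sigma',\eta)$ determines $Q$ up to $O(1)$ possibilities. It follows that
$$H(\sigma'\mid\sigma,\eta)\le H(\sigma'\mid Q,\eta)+O(1)\le H(\sigma')-H(Q\mid\eta)+O(1).$$
Applying (2.3) for each value of $\tau$ gives
$$H(Q\mid\eta)\ge H(Q\mid\mathcal P_0,\tau)\ge(\chi_k+\chi_{k+1})L-o(L).$$
Hence, by (2.2),
$$H(\sigma,\sigma'\mid\eta)\le(4h-\chi_k-\chi_{k+1})L+o(L).$$
Comparing with (2.9) proves (2.5), and hence (b).

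**Step 4: proof of (c).** We know that $\chi(P)\le\min(h,d)$. Assume that $\chi(P)<h$. We verify the hypothesis of (b) by an argument of Ledrappier–Young type [16].

Let $\mathcal G_n$ be generated by $\mathcal P_n$ and $\pi_1w_n$, and put $\gamma=H(\sigma_1\mid\mathcal G_0)$. For each $\varepsilon>0$ there is $\rho>0$ such that, for every random vector $V$,
$$|V-\pi_1w|\le\rho\ \text{ a.s.}\quad\Longrightarrow\quad H(\sigma_1\mid\mathcal P_0,V)\le\gamma+\varepsilon. \tag{2.10}$$
Indeed, martingale convergence gives a finite partition $\mathcal Q$ of $\mathbb R^d$, with boundaries null for the law of $\pi_1w$, such that $H(\sigma_1\mid\mathcal P_0,\mathcal Q(\pi_1w))\le\gamma+\varepsilon/2$. For small $\rho$, the vectors $V$ and $\pi_1w$ lie in the same atom with probability close to 1. Fano's inequality then gives (2.10).

By the chain rule,
$$Lh\le\chi_1(L)+\sum_{n=0}^{L-1}H(\sigma_{n+1}\mid\mathcal P_n,[\pi_1w]_L).$$
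By (2.1), the $n$th conditioning determines $\pi_1w_n$ up to $O(M^{n-L})$. So (2.10) and stationarity bound all but $O_\varepsilon(1)$ of the terms by $\gamma+\varepsilon$. Hence $\gamma\ge h-\chi(P)>0$.

Again by (2.1), $\mathcal G_n$ is generated by $\mathcal G_0$ and $\sigma_1^n$. The chain rule for information and the ergodic theorem show that the conditional probability, given $\mathcal G_0$, of the observed word $\sigma_1^L$ is almost surely $M^{-(\gamma+o(1))L}$. So the conditional law of $(\sigma_n)_{n\ge1}$ has no atoms. Given $\mathcal G_0$, the value of $x$ determines this sequence up to two possibilities. Thus the law of $x$ given $\mathcal G_0$ has no atoms. Its law given $(\theta,y)$ is a mixture of these laws, so it has none either. Now (b) gives $\chi(P)=d$. ∎

**Lemma 2.2.** *Let $N\to\infty$ along a sequence. For each $N$, let $\mathbb P_N$ be a probability measure on $\Omega$ under which $(\theta,y)$ is constant. Suppose that $P_N=\frac1N\sum_{n<N}F^n_*\mathbb P_N$ converges weakly to $P$. Then $P$ is $F$-invariant, and*
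$$h(P)-\chi(P)\ge\limsup_N\tfrac1NH_{\mathbb P_N}(u_1^N).$$

*Proof.* Each $\theta_i$ is uniformly distributed under $P$. The map $F$ is continuous wherever no $\theta_i$ or $\theta_i^+$ vanishes, hence $P$-almost everywhere. Invariance follows.

Let $\mathcal Q$ be a finite partition of the states with $P$-null boundaries. Under $\mathbb P_N$, the state at time $n$ is a function of $u_1^n$. Concavity of conditional entropy and telescoping give
$$H_{P_N}(u_1^L\mid\mathcal Q)\ge\frac1N\sum_{n<N}H_{\mathbb P_N}(u_{n+1}^{n+L}\mid u_1^n)\ge\frac{L\,H_{\mathbb P_N}(u_1^N)-L^2}{N}.$$
Let $N\to\infty$, take the infimum over $\mathcal Q$, and apply Theorem 2.1(a). ∎

## 3. Most segments are good

For large real $t$ put $n_i=\lfloor t/\log b_i\rfloor$. For $z\in\mathbb T^d$, let $\mathcal E_{t,i}(z)$ be the empirical measure of the points $b_i^jz_i$, $0\le j<n_i$. Given target measures $\mu_i$, put
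$$D_t(z)=\sum_iW(\mathcal E_{t,i}(z),\mu_i),\qquad \rho_t(\zeta)=\sum_i\frac1{n_i}\sum_{j<n_i}\|b_i^j\zeta_i\| .$$
Here $W$ is the Kantorovich distance between measures on $\mathbb T$, and $\|\cdot\|$ is the distance to $\mathbb Z$. Then
$$|D_t(z)-D_t(z')|\le\rho_t(z-z'),\qquad \rho_t(\zeta)=O(1/t)\ \text{ if }\ \zeta=O(e^{-t}). \tag{3.1}$$

In §§3–4, $\mu_i$ is the law of a number whose base-$b_i$ digits are independent with distribution $p_i$. Put $\mu=\prod_i\mu_i$ and $\Delta=\sum_i\delta(p_i)$. Let $K$ be an admissible digit set with base $g$ and digits $A$. Let $\nu$ be the measure on $K$ for which the digits are independent and uniform on $A$. If $K=[0,1]$, then $\nu$ is Lebesgue measure, and we take $g$ to be a prime larger than every $b_i$. Thus $g$ is always independent of each $b_i$. Assume that
$$s:=\dim K-\Delta>0 .$$
In particular, each $\mu_i$ is non-atomic. All our lower bounds come from the following theorem.

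**Theorem 3.1.** *For every $\varepsilon>0$ there is $t_0$ such that, for all $t\ge t_0$ and every state $(\theta,y)$,*
$$\nu\{x: D_t(y+x\lambda(\theta))\le\varepsilon\}\ge e^{-(\Delta+\varepsilon)t}.$$

We treat most states in this section and all states in the next.

**Lemma 3.2.** *Let $z\sim\mu$ and $x\sim\nu$ be independent, and put $y=z-x\lambda(\theta)\bmod1$. Let $\psi_L(\theta)$ be the entropy, in base $g$, of $\lfloor g^Ly\rfloor$. Then $\psi_L(\theta)/L\to d$ uniformly in $\theta$.*

*Proof.* Use §2 with $M=g$. Let $m$ be Haar measure on a coset of $G$, and choose $\theta\sim m$ independently of $(z,x)$. The map $F$ rotates $\theta$ and shifts the digits of $z$ and $x$. So the resulting measure $P$ is invariant, and $h(P)=\dim K+d-\Delta>d$.

It is also ergodic. Indeed, consider two functions, each a product of a function of $\theta$ and a function of finitely many digits. At large time separation their digit factors are independent given $\theta$, with means that do not depend on $\theta$. The rotation is ergodic for $m$, so the correlations converge in the Cesàro sense to the product of the means. Theorem 2.1(c) now gives
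$$\frac1L\int\psi_L\,dm\longrightarrow d. \tag{3.2}$$

For fixed $\theta$, the vector $w_L$ is independent of $\sigma_1^L$ and has the law of $w$ at parameter $\theta+L\alpha$. As in (2.3), relation (2.1) gives
$$\psi_{L+L'}(\theta)\ge\psi_L(\theta)+\psi_{L'}(\theta+L\alpha)-C$$
for a constant $C$. Cutting $[0,N]$ into blocks of length $L$ and averaging over the $L$ offsets, we get
$$\psi_N(\theta)\ge\frac1L\sum_{n=0}^{N-L}\big(\psi_L(\theta+n\alpha)-C\big)-C.$$

Suppose that $\psi_N(\theta^N)\le(d-\varepsilon)N$ along a sequence. We may assume that $\theta^N$ converges in $\mathbb T^d$. The points $\theta^N+n\alpha$, $n<N$, then equidistribute for Haar measure $m$ on a coset of $G$. The function $\psi_L$ varies by $O(1)$ on each grid cube of side $g^{-L}$, and these cubes have $m$-null boundaries. So $d-\varepsilon\ge\frac1L\int\psi_L\,dm-O(1/L)$ for every $L$. This contradicts (3.2). ∎

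Fix $0<\varepsilon<s$. Let $M=g^L$ be large, and put
$$t=\log M,\qquad R=\lceil M^{s-\varepsilon}\rceil\ge2 .$$
Let $A_M$ be the set of integers $0\le u<M$ whose $L$ base-$g$ digits lie in $A$. Then $|A_M|=M^{\dim K}\ge R$.

A *cube* now means a half-open cube of the grid of side $1/M$ in $[0,1)^d$. A *cell* is a set of states $I\times J$, where $I$ and $J$ are cubes. A cell is *good* if there is a set $U\subset A_M$ of size $R$ such that
$$D_t(z)\le\varepsilon\quad\text{at every point of $\Omega$ with }(\theta,y)\in I\times J\text{ and }u_1\in U .$$
Otherwise it is *bad*.

**Proposition 3.3.** *There are positive numbers $\beta_M\to0$ such that, for every cube $I$, at most $\beta_MM^d$ cells $I\times J$ are bad.*

*Proof.* Fix $\theta\in I$ and take $z,x,y$ as in Lemma 3.2. All estimates below are uniform in $\theta$.

The *box* of $z$ is the set of points that share the first $n_i$ digits of $z_i$ for each $i$. Let $Z$ be the set of $z$ with $D_t(z)\le\varepsilon/3$ whose box has $\mu$-measure at most $M^{-d+\Delta+\varepsilon/2}$. By the ergodic theorem, $\mu(Z)\to1$.

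Given a cube $J$ and $u\in A_M$, the conditions $y\in J$ and $u_1=u$ confine $z$ to at most $3^d$ boxes. Since $z$ and $u_1$ are independent,
$$\Pr(y\in J,\ u_1=u,\ z\in Z)\le3^dM^{-d-s+\varepsilon/2}.$$
Call $J$ *rich* if this probability is positive for at least $R$ values of $u$. Let $\mathcal R$ be the union of the rich cubes. Summing over the other cubes gives
$$\Pr(y\notin\mathcal R)\le3^dM^{-\varepsilon/2}+1-\mu(Z)=o(1).$$
By Lemma 3.2 there must be at least $M^{d-o(1)}$ rich cubes. Thus $\operatorname{Leb}(\mathcal R)\ge e^{-o(t)}$.

We enlarge $\mathcal R$ as in the blowing-up lemma [17]. McDiarmid's inequality [18] says the following. If $\varphi$ is a function of independent variables, and changing the $j$th variable changes $\varphi$ by at most $c_j$, then
$$\Pr(|\varphi-\mathbb E\varphi|\ge a)\le2\exp\Big(-2a^2\Big/\sum c_j^2\Big).$$
Apply this, under Lebesgue measure on $\mathbb T^d$, to $\varphi(y)=\inf_{y^*\in\mathcal R}\rho_t(y-y^*)$. The variables are the first $n_i$ digits of each $y_i$, together with its remaining tail. Changing one of them changes $\varphi$ by at most $1/n_i$, so $\sum c_j^2=O(1/t)$. Since $\varphi$ vanishes on a set of measure at least $e^{-o(t)}$, we get $\mathbb E\varphi=o(1)$.

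Consequently all but $o(M^d)$ cubes $J$ contain a point $y^\circ$ with $\rho_t(y^\circ-y^*)<\varepsilon/3$ for some $y^*\in\mathcal R$. For such $J$, let $U$ consist of $R$ digits witnessing that the cube of $y^*$ is rich. For $u\in U$, the point $y^*+u\lambda(\theta)/M$ lies within $O(1/M)$ of $Z$. At any point of $\Omega$ with state in $I\times J$ and $u_1=u$, the value of $z$ lies within $O(1/M)$ of $y^\circ+u\lambda(\theta)/M$. By (3.1), $D_t(z)\le2\varepsilon/3+O(1/t)$. So $I\times J$ is good when $M$ is large. ∎

## 4. Every segment is good in the long run

For each cell, fix a set $U\subset A_M$ of size $R$. For a good cell use a set as in the definition, and for a bad cell use any set. Given an initial state, generate $u_1,u_2,\dots$ by choosing $u_{n+1}$ uniformly from the set $U$ of the cell containing $(\theta_n,y_n)$. Call the time $n$ *bad* if that cell is bad.

**Proposition 4.1.** *Suppose that $M$ is large enough. Then there is $N_0$ such that, for all $N\ge N_0$ and every initial state, the expected number of bad times $n<N$ is at most $\varepsilon N$.*

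*Proof.* Suppose that the conclusion fails for some $M$. Take offending laws $\mathbb P_N$ with $N\to\infty$, and pass to a subsequence so that $P_N\to P$ as in Lemma 2.2. The invariant measure $P$ has three properties.

1. If $\mathcal C$ is the union of the closures of the bad cells, then $P((\theta,y)\in\mathcal C)\ge\varepsilon$.
2. Almost surely, $u_1$ lies in the set $U$ of some cell whose closure contains $(\theta,y)$.
3. For every word $a$ of length $n$, almost surely $P(u_1^n=a\mid\theta,y)\le R^{-n}$.

The first two hold because they concern closed sets. For the third, every continuous function $\varphi\ge0$ of the state satisfies
$$\int\varphi\,1_{\{u_1^n=a\}}\,dP_N\le R^{-n}\int\varphi\,dP_N,$$
and this inequality passes to the limit.

In the rest of the proof, $H$ uses natural logarithms. By property 3 and Theorem 2.1(a) and (b),
$$H(\sigma_1\mid\theta)\ge h(P)\log M\ge d\log M+\log R .$$
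By property 2, given $\theta$ and $[y]_1$, the digit $u_1$ takes at most $6^dR$ values. So (F2) gives
$$H(\sigma_1\mid\theta)\le H([y]_1\mid\theta)+\log(6^dRC_0).$$
The terms $\log R$ cancel, and we obtain
$$H([y]_1\mid\theta)\ge d\log M-\log(6^dC_0). \tag{4.1}$$
The loss in (4.1) does not depend on $M$.

Given $\theta$, the event $(\theta,y)\in\mathcal C$ restricts $[y]_1$ to at most $6^d\beta_MM^d$ values. If $6^d\beta_M<1$, property 1 therefore gives
$$H([y]_1\mid\theta)\le\log2+d\log M+\varepsilon\log(6^d\beta_M).$$
Since $\beta_M\to0$, this contradicts (4.1) for all large $M$. ∎

*Proof of Theorem 3.1.* Fix a large $M$ and keep $t=\log M$. Let $t'$ be large and put $N=\lfloor t'/t\rfloor$. By Markov's inequality, with probability at least $1/2$ there are at most $2\varepsilon N$ bad times $n<N$. Each possible word $u_1^N$ has probability $R^{-N}$, so at least $R^N/2$ words have this property. The points of $K$ beginning with these words have $\nu$-measure at least
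$$\tfrac12R^NM^{-N\dim K}\ge\tfrac12e^{-(\Delta+\varepsilon)t'} .$$

Consider such a point. We have $\kappa_{n,i}\in\{n_i,n_i+1\}$, where $n_i=\lfloor t/\log b_i\rfloor$. So, apart from $O(N+t)$ terms, the orbit defining $\mathcal E_{t',i}(z)$ is the concatenation of the orbits defining $\mathcal E_{t,i}(z_n)$ for $n<N$. At good times $D_t(z_n)\le\varepsilon$, and always $D_t\le d/2$. By convexity of $W$,
$$D_{t'}(z)\le\frac1N\sum_{n<N}D_t(z_n)+O\Big(\frac1t+\frac1N\Big)\le(d+2)\varepsilon$$
when $M$ and $N$ are large. All thresholds are independent of the initial state. As $\varepsilon$ is arbitrary, the theorem follows. ∎

## 5. Upper bounds

We now drop the assumptions of §3 on the measures $\mu_i$.

**Proposition 5.1.** *Let $K$ be admissible, and let $t\to\infty$ along a sequence. For each $t$, take a state $(\theta,y)$ and a nonempty $e^{-t}$-separated set $E_t\subset K$. Suppose that $\frac1t\log|E_t|\to\gamma$, and that the average of $\mathcal E_{t,i}(y+x\lambda(\theta))$ over $x\in E_t$ converges weakly to $\mu_i$ for each $i$. Then there are decompositions $\mu_i=\int\mu_i^\omega\,d\omega$ into $T_{b_i}$-invariant probability measures, over a common probability space, such that*
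$$\gamma\le\int\Big(\dim K-\sum_i\delta(\mu_i^\omega)\Big)_+d\omega .$$

*Proof.* Take $M=g$, chosen as in §3, and $N=\lfloor t/\log g\rfloor$. Define $\mathbb P_N$ by choosing $x$ uniformly from $E_t$ and expanding it with digits in $A$. Lemma 2.2 gives a subsequential limit $P$ with $\gamma\le h(P)-\chi(P)$.

Let $P=\int P_\omega\,d\omega$ be the ergodic decomposition. Then $h(P)=\int h(P_\omega)\,d\omega$. Concavity of conditional entropy gives $\chi(P)\ge\int\chi(P_\omega)\,d\omega$. By Theorem 2.1(c),
$$\gamma\le\int(h(P_\omega)-d)_+\,d\omega. \tag{5.1}$$

Define $\mu_i^\omega$ by
$$\int\varphi\,d\mu_i^\omega=\frac1{L\alpha_i}\int\sum_{0\le j<\lfloor\theta_i+L\alpha_i\rfloor}\varphi(b_i^jz_i)\,dP_\omega .$$
By invariance of $P_\omega$, the right side is the same for every $L\ge1$. For $L=1$ and continuous $\varphi$, the integrand is continuous $P$-almost everywhere. Integrating it against $P_N$ and passing to the limit shows that $\int\mu_i^\omega\,d\omega=\mu_i$.

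Letting $L\to\infty$ shows that $\mu_i^\omega$ is the limit, in total variation, of the Cesàro averages of the laws of $b_i^jz_i$ under $P_\omega$. So it is an invariant probability measure. Let $H_r$ be the entropy of $r$ consecutive digits under $\mu_i^\omega$. By subadditivity and concavity, the first $n$ digits of $z_i$ have entropy at most $\frac nr(H_r+o(1))+O(r)$ as $n\to\infty$. Hence their upper entropy rate is at most $h_{KS}(\mu_i^\omega)$. Also $u_j\in A$ almost surely. By (2.2), for almost every $\omega$,
$$h(P_\omega)\le\dim K+\sum_i\big(1-\delta(\mu_i^\omega)\big).$$
Substituting this in (5.1) completes the proof. ∎

**Corollary 5.2.** *In Proposition 5.1 we have $\gamma\le(\dim K-\Delta)_+$ in each of the following cases.*

1. *Each $\mu_i$ is ergodic, and $\Delta=\sum_i\delta(\mu_i)$.*
2. *Each $\mu_i$ is carried by a digit set $K_i$ in base $b_i$, taken modulo 1, and $\Delta=\sum_i(1-\dim K_i)$.*
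3. *$K=[0,1]$, the positive vectors $p_i$ satisfy (1.1), and $\sum_i\int\phi_i\,d\mathcal E_{t,i}\ge\Delta-o(1)$ uniformly on $E_t$, where $\phi_i(\zeta)=\log_{b_i}\big(b_i\,p_i(\lfloor b_i\zeta\rfloor)\big)$.*

*Proof.* In case 1, extremality gives $\mu_i^\omega=\mu_i$ almost surely. In case 2, $\delta(\mu_i^\omega)\ge1-\dim K_i$ almost surely.

In case 3, let $\bar\phi_i$ be the upper semicontinuous envelope of $\phi_i$ on $\mathbb T$. We claim that $\int\bar\phi_i\,d\mu'\le\delta(\mu')$ for every $T_{b_i}$-invariant $\mu'$. For the point mass at 0 this holds because $\bar\phi_i\le1$. If $\mu'(\{0\})=0$, then $\mu'$ charges no discontinuity of $\phi_i$, and Gibbs' inequality gives
$$h_{KS}(\mu')\le H_{\mu'}(\text{first digit})\le-\int\log p_i(\lfloor b_i\zeta\rfloor)\,d\mu'(\zeta).$$
The claim follows because both of its sides are affine in $\mu'$. By (1.1), $\sum_i\max\bar\phi_i\le1$. Hence
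$$\Big(1-\sum_i\delta(\mu_i^\omega)\Big)_+\le1-\sum_i\int\bar\phi_i\,d\mu_i^\omega .$$
Integrating, and using upper semicontinuity, gives $\gamma\le1-\sum_i\int\bar\phi_i\,d\mu_i\le1-\Delta$. ∎

## 6. Proofs of the main results

### Existence and lower bounds in Theorems A, B and C

We prove one statement that covers all three:

> Let $K$ be admissible, let the $f_b$ be increasing affine maps, and let $(p_{b^m})$ be consistent with $\Delta=\sum_b\sup_m\delta(p_{b^m})\le\dim K$. Then the set of $x\in K$ such that $f_b(x)$ has frequencies $p_{b^m}$ for all $b,m$ is uncountable and has dimension at least $\dim K-\Delta$.

Theorem A is a special case. For Theorem C take $p_{b^m}=p_b^{\otimes m}$; condition (1.1) implies $\Delta\le1$.

For Theorem B, let $p_{b^m}$ be the law of the first $m$ digits under $\mu_b$. This family is consistent, and $\sup_m\delta(p_{b^m})=\delta(\mu_b)$. If a number has these frequencies, then the upper and lower frequencies of each word of length $r$ differ from its $\mu_b$-measure by at most $r/m$, for every $m\ge r$. So the number is generic for $\mu_b$.

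We turn to the statement itself. A *cylinder of depth $k$* is a set $\xi+g^{-k}K$ obtained by fixing the first $k$ digits. If $K=[0,1]$ we may use $g=2$ here, since the conclusion of Theorem 3.1 does not then involve $g$.

For $j\ge2$, let $\mathcal B_j$ consist of the first $j$ elements of $\mathcal B$, or all of them if there are fewer. For $b\in\mathcal B_j$, define a probability vector on the digits in base $b^{j!}$ by
$$q_{b,j}=(1-\tfrac1j)\,p_{b^{j!}}+\tfrac1j\cdot(\text{uniform vector}).$$
By concavity of entropy, $\sum_{b\in\mathcal B_j}\delta(q_{b,j})\le(1-\frac1j)\Delta$. Put $\gamma_j=\dim K-(1-\frac1j)\Delta>0$.

**Claim.** *There is an integer $L_j$ such that every cylinder of sufficiently large depth $k$ contains*
$$R_j=\lceil g^{(1-1/j)\gamma_jL_j}\rceil\ge2$$
*cylinders of depth $k+L_j$ whose points $x$ have the following property. For all $b\in\mathcal B_j$ and $m\le j$, the base-$b^m$ digits of $f_b(x)$ in positions between $k\log g/\log b^m$ and $(k+L_j)\log g/\log b^m$ have distribution within $2/j$ of $p_{b^m}$ in total variation.*

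Write $x=\xi+g^{-k}x'$ with $x'\in K$, and put $B=b^{j!}$. For large $k$ there is an integer $n\geq0$, with $n=k\log g/\log B+O_j(1)$, such that
$$B^nf_b(x)=y_b+x'B^{-\theta_b},\qquad\theta_b\in[0,1).$$
Apply Theorem 3.1 to the bases $b^{j!}$ and the vectors $q_{b,j}$, with small $\varepsilon$ and $t=L_j\log g$. The resulting set of $x'$ meets at least $g^{(\gamma_j-\varepsilon)L_j}$ cylinders of depth $L_j$. By (3.1), $D_t\le\varepsilon+O_j(1/t)$ on each of them.

The target measures have no atoms. So for small $\varepsilon$ and large $L_j$, the corresponding base-$B$ digits have distribution within $1/(2j)$ of $q_{b,j}$, and hence within $3/(2j)$ of $p_B$. Splitting them into base-$b^m$ digits sends $p_B$ to $p_{b^m}$ and does not increase total variation. The $O_j(1)$ digits at the two ends are negligible for large $L_j$. This proves the claim.

Start from one deep cylinder. Apply the claim $N_2$ times with $j=2$, then $N_3$ times with $j=3$, and so on, each time to all cylinders retained so far. Choose $N_j$ so large that the depth reached suffices for stage $j+1$ and exceeds $jL_{j+1}$.

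A step at depth $k$ then increases the depth by $o(k)$. So every point of the limit set has the required frequencies. The limit set is uncountable because every $R_j\ge2$.

Distribute unit mass equally at each step. Since $(1-\frac1j)\gamma_j\to\dim K-\Delta$, a retained cylinder of depth $k$ has mass at most $g^{-(\dim K-\Delta-o(1))k}$. Consecutive depths have ratio tending to 1, so an interval of length $r$ has mass at most $r^{\dim K-\Delta-o(1)}$. The mass distribution principle gives the dimension bound. ∎

### Upper bounds in Theorems B and C

It suffices to treat finite $\mathcal B$. We may also restrict to one deep cylinder of $K$. After rescaling it and multiplying by powers of the bases, the maps $f_b$ become the coordinates of $x\mapsto y+x\lambda(\theta)$.

Suppose that the dimension exceeds a number $\gamma_0$ which is larger than the claimed value. Fix $j$. The set is a countable union, over $t_0$, of subsets on which the statistics at every time $t\ge t_0$ are within $1/j$ of their targets. For Theorem B this means $D_t\le1/j$, and for Theorem C it refers to the digit frequencies.

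One of these subsets has upper box dimension greater than $\gamma_0$. So it contains an $e^{-t}$-separated set of size at least $e^{\gamma_0t}$ for some $t\ge\max(j,t_0)$. Let $j\to\infty$ and pass to a subsequence. This contradicts case 1 of Corollary 5.2 for Theorem B, and case 3 for Theorem C. ∎

### Proof of Theorem D

Put $t=\log N$, $k_i=\lceil t/\log b_i\rceil$, $\theta_i=k_i-t/\log b_i$ and $y=0$. For $x=n/N$ we have $z_i=n/b_i^{k_i}$, whose first $k_i$ digits are those of $n$.

Apply Theorem 3.1 with $K=[0,1]$, letting $\varepsilon\to0$ slowly, and replace each $x$ by $\lfloor Nx\rfloor/N$. By (3.1), we obtain at least $N^{1-\Delta-o(1)}$ integers with $D_t(z)=o(1)$. The target measures have no atoms, so part 1 follows.

The lower bound in part 2 is the case where $p_i$ is uniform on $A_i$. For the upper bound, take $E_t$ to be the set of $n/N$ with $n$ among the integers counted. Every limit measure $\mu_i$ is carried by the digit set with digits $A_i$. So case 2 of Corollary 5.2 applies. ∎

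### Proof of Corollary E

For part 1, Legendre's formula gives
$$v_p\binom{2n}{n}=\#\{j\ge1:\{n/p^j\}\ge\tfrac12\}.$$
Each base-$p$ digit of $n$ exceeding $p/2$ contributes to this count. So the upper bound follows from Theorem D.

For the lower bound we may take $N=3^k$. Repeat the proof of Theorem D with $g=3$, $A=\{0,1\}$ and bases 5 and 7. Take $p_i$ uniform on the digits less than $b_i/2$, so that $\dim K-\Delta=\gamma>0$. Each value of $\lfloor Nx\rfloor$ has $\nu$-measure $N^{-\dim K}$. We obtain at least $N^{\gamma-o(1)}$ integers $n$ with ternary digits in $\{0,1\}$ and $D_t(z)=o(1)$.

For these integers $3\nmid\binom{2n}{n}$. The measures $\mu_i$ are non-atomic and carried by $[0,\frac12]$, so they give no mass to the closed arc $[\frac12,1]$. Legendre's formula now shows that $v_5$ and $v_7$ are $o(\log N)$.

For part 2, let $s_2,s_3$ denote the digit sums. Let $\beta=0.196\ldots$ minimize
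$$\Lambda(\beta)=\log_2\frac{1+e^\beta}2+\log_3\frac{1+e^{-\beta}+e^{-2\beta}}3 .$$
Then $1+\Lambda(\beta)=0.98151\ldots$. Take binary digit probabilities proportional to $e^{\beta a}$ and ternary ones proportional to $e^{-\beta a}$. The sum in (1.1) is less than $0.31$, and
$$\sum_i\int\phi_i\,d\mathcal E_{t,i}=\frac{\beta\,(s_2(n)-s_3(n))}{\log N}-\Lambda(\beta)+o(1).$$
Case 3 of Corollary 5.2 gives the upper bound. The equation $\Lambda'(\beta)=0$ says that integers with these digit frequencies satisfy $s_2(n)-s_3(n)=o(\log N)$. It also gives $\sum_i\delta(p_i)=-\Lambda(\beta)$. So Theorem D gives the lower bound. ∎

**Remark 6.1.** The theorem of [3] is recovered as follows. Fix $b$ and a finite set $\mathcal M$ of exponents that is closed under taking divisors. For each $n\notin\mathcal M$, Lemma 5 of [3] gives a set of words whose random concatenation has uniform frequencies in base $b^m$ for $m\in\mathcal M$, but not in base $b^n$. Its frequencies form a consistent family.

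Mix these families with the uniform family, using small, summable, independent random weights with continuous distributions. Almost surely the mixture is uniform exactly for $m\in\mathcal M$, since each unwanted uniformity is a nontrivial linear condition on the weights. By concavity, its deficiency is at most the sum of the weights. Do this for every $b$ that is not a perfect power, using the uniform family where normality is required. Then $\Delta$ can be made arbitrarily small. Theorem A gives existence and full dimension, and in addition all digit frequencies exist.
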